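\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newenvironment{defi}{\par\medskip\noindent{\sc Definition}. }{\par\medskip}
\newenvironment{notas}{\par\medskip\noindent{\sc Notations}. }{\par\medskip}
\newenvironment{remks}{\par\medskip\noindent{\sc Remarks}. }{\par\medskip}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\ft{{\mathfrak t}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\seg}{seg}

\begin{document}

\title[A local Hopf theorem]{A local Hopf theorem for the stable norm of Riemannian tori in dimension 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Hopf and Bangert, a Riemannian 2-torus whose stable norm is Euclidean is flat. We show that a small part of this information is enough. The metric is flat as soon as
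\begin{itemize}
\item its stable norm agrees with a Euclidean norm on a set of directions of positive measure;
\item or its stable norm has second order contact with one Euclidean norm at two non-parallel KAM directions.
\end{itemize}
No closeness to a flat metric is assumed. In particular, a flat 2-torus is determined among all Riemannian 2-tori by its marked lengths on any set of classes of positive upper density. Both results come from the equality case of a sharp two-point inequality satisfied by every stable norm. This inequality also gives local obstructions to being a stable norm: for $1<q<2$, no stable norm agrees with the $\ell^q$ norm on a set of directions of positive measure.
\end{abstract}

\maketitle

\section{Introduction and Main Results.}

\subsection{Main results}
Let $g$ be a smooth Riemannian metric on $\T^2=\R^2/\Z^2$. Its {\em marked length spectrum} gives, for each $k\in\Z^2$, the least length $L_g(k)$ of a closed curve in the class $k$. This function extends to a norm $\|\cdot\|$ on $H_1(\T^2,\R)=\R^2$, the {\em stable norm} of $g$. We study three questions.
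\begin{itemize}
\item Can one recognize a flat metric from a part of its marked length spectrum, for instance from the classes in a thin cone?
\item Can the stable unit circle of a non-flat metric contain an arc of an ellipse centred at the origin?
\item Which arcs can occur in a stable unit circle?
\end{itemize}
We first recall what is known.

E.~Hopf \cite{Hopf} proved that a Riemannian 2-torus without conjugate points is flat. Mather \cite{Mather} and Bangert \cite{Ban2} showed that the stable norm is differentiable in a rational direction exactly when the shortest closed geodesics in that direction foliate the torus. Bangert deduced that a metric with the marked length spectrum of a flat metric is flat \cite[Theorem 6.1]{Ban2}. See \cite{FLS} for recent rigidity results about the stable norm, and \cite{MNS} for rigidity near flat metrics in higher dimension.

This proof needs all the directions. Hopf's argument integrates a Riccati equation over the whole unit tangent bundle, where the Gauss--Bonnet formula cancels the curvature term. Over the region filled by a sector of directions, nothing cancels this term. Moreover, tori of revolution show that a non-flat metric can have foliations by minimizing geodesics in all the directions of a sector. In negative curvature, rigidity from a part of the marked length spectrum has been studied in \cite{Sawyer,Hao}. For arbitrary metrics on the torus, the first two questions were open as far as we know.

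Our main theorem answers both. Its hypothesis is weaker than agreement on a sector, and it does not have to involve any rational direction.

\begin{theorem}\label{Tmain}
Let $g$ be a smooth Riemannian metric on $\T^2$ and let $g_0$ be a flat metric. Assume that their stable norms agree on a set of directions of positive Lebesgue measure. Then $g$ is flat, and it is isometric to $g_0$ by a diffeomorphism homotopic to the identity.
\end{theorem}

A set $A\subset\Z^2$ has {\em positive upper density} if $\limsup_{R\to\infty}R^{-2}\,\sharp\{k\in A;\ |k|\le R\}>0$. The integer points of any non-empty open cone are an example.

\begin{cor}\label{Clength}
If $g_0$ is flat and $L_g=L_{g_0}$ on a subset of $\Z^2$ of positive upper density, then $g$ is isometric to $g_0$.
\end{cor}

There is also a consequence for the inverse problem of periodic homogenization, for which we refer to \cite{LTY}.

\begin{cor}\label{Chom}
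Let $V\in C^\infty(\T^2)$ and let $\overline H$ be the effective Hamiltonian of $\frac12|p|^2+V(x)$. If one level curve $\{\overline H=E\}$ with $E>\max V$ meets an ellipse centred at the origin in a set of positive length, then $V$ is constant.
\end{cor}

When the invariant tori are regular, two directions are enough.

\begin{defi}
\begin{itemize}
\item A {\em KAM torus} is an invariant torus of the geodesic flow that is the graph of a $C^1$ 1-form of norm $1$, and on which the flow is $C^1$ conjugate to an irrational linear flow. Its rotation vector $h\in\R^2$ is called a {\em KAM direction}.
\item Two norms have {\em second order contact} at $h$ if their difference at $h+v$ is $o(|v|^2)$ as $v\to0$.
\end{itemize}
\end{defi}

\begin{theorem}\label{TKAM}
If the stable norm of $g$ has second order contact with one and the same Euclidean norm at two non-parallel KAM directions, then $g$ is flat.
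\end{theorem}

\begin{remks}
\begin{enumerate}
\item One KAM direction is not enough. The stable norm of a non-flat torus of revolution is smooth with positive curvature outside one line (see \cite{KS}). So it has second order contact with some Euclidean norm at each of its KAM directions.
\item No finite set of classes can be used in Corollary \ref{Clength}. Choose one closed $g_0$-geodesic in each class, and increase $g_0$ conformally in a disc that misses these curves. The chosen marked lengths do not change.
\end{enumerate}
\end{remks}

We now turn to the third question. It is the local form of the realization problem for stable norms, see \cite{BB}. The classical local restrictions are strict convexity and differentiability in irrational directions. We find a new one, which is best stated for the dual norm.

\begin{notas}
Let $\Gamma\subset H^1(\T^2,\R)$ be the unit circle of the dual of the stable norm. It is a $C^1$ convex curve. We parametrize it by $\gamma:\R\to\Gamma$ in such a way that
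$$\gamma\wedge\gamma'=1,$$
where $\wedge$ is the determinant. For almost every $\tau$ the derivative $\gamma''(\tau)$ exists, and then
$$\gamma''(\tau)=-\kappa(\tau)\gamma(\tau)\quad\text{with}\quad\kappa=\gamma'\wedge\gamma''\ge0 .$$
The function $\kappa$ is the {\em centro-affine curvature} of $\Gamma$.
\end{notas}

\begin{theorem}\label{Tineq}
For every smooth Riemannian metric $g$ on $\T^2$, there is a subset $\Sigma$ of full measure in $\{\kappa>0\}$ such that, for all $s,t\in\Sigma$,
\begin{equation}\label{Eineq}
\big(\gamma'(s)\wedge\gamma'(t)\big)^2\le\Big(1-\big(\gamma(t)\wedge\gamma'(s)\big)^2\Big)\,\kappa(s)^{1/3}\kappa(t)^{2/3}.
\end{equation}
If equality holds for one pair $s,t\in\Sigma$ with $\gamma(t)\ne\pm\gamma(s)$, then $g$ is flat.
\end{theorem}

For a Euclidean norm, \eqref{Eineq} is an equality for all $s$ and $t$. For other norms it can fail, and this gives the obstruction.

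\begin{cor}\label{Cobstr}
Let $N_0$ be a norm whose unit circle is smooth with positive curvature in an open cone $C$. Let $\kappa_0$ be the centro-affine curvature of the dual arc, parametrized as above, and assume that $(\kappa_0^{-2/3})''>0$. Then no stable norm of a smooth Riemannian 2-torus agrees with $N_0$ on a set of directions of $C$ of positive measure.

In particular, for $1<q<2$, every such stable norm differs from the $\ell^q$ norm in almost every direction.
\end{cor}

All these statements rest on two propositions. They concern a measurable substitute for a geodesic foliation equipped with an invariant density.

\begin{defi}
A {\em calibrated pair at $\tau$} is a pair $(\sigma,m)$ such that
\begin{itemize}
\item $\sigma$ is a measurable closed 1-form on $\T^2$ of class $\gamma(\tau)$, with $|\sigma|=1$ almost everywhere;
\item $m\in L^3(\T^2)$ is non-negative, and the 1-form $m\,{*\sigma}$ is closed of class $\gamma'(\tau)$.
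\end{itemize}
Its {\em cubic mass} is $\int m^3\,dA$.
\end{defi}

\begin{proposition}\label{Ppairs}
Assume that there are calibrated pairs at $s$ and at $t$, with cubic masses at most $K_s$ and $K_t$. Then
$$\big(\gamma'(s)\wedge\gamma'(t)\big)^2\le\Big(1-\big(\gamma(t)\wedge\gamma'(s)\big)^2\Big)\,K_s^{1/3}K_t^{2/3}.$$
If the two sides are equal and non-zero, then $g$ is flat.
\end{proposition}

\begin{proposition}\label{Pexist}
For almost every $\tau$ such that $\kappa(\tau)>0$, there is a calibrated pair at $\tau$ whose cubic mass is at most $\kappa(\tau)$.
\end{proposition}

Most of the work goes into Proposition \ref{Pexist}. We assume no integrability, so the Busemann functions may have singularities and the stable norm may have a corner in every rational direction. The proof uses two known techniques.
\begin{itemize}
\item Arnaud and Zavidovique \cite{AZ} showed, for $C^0$-integrable twist maps, that the normalized area between two nearby invariant curves tends to an invariant measure. They identified the primitive of this measure with a derivative of the generating function in the cohomology class. We use this construction for ordered graphs of differentials of Busemann functions. For the corresponding order property of twist maps, see \cite{AZ2}.
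\item Ivanov \cite{Iv} bounded areas by means of the polygons spanned by the cyclically ordered differentials of distance functions; see also \cite{BI}. We use such polygons inscribed in short arcs.
\end{itemize}
Related estimates, which bound difference quotients in the cohomology class by second differences of the effective Hamiltonian, are due to Evans and Gomes \cite{EG}.

\subsection{Notations and definitions}\label{ssnota}

\begin{notas}
\begin{itemize}
\item The lift of $g$ to $\R^2$ is also denoted by $g$. We write $dA$ for the area form and $*$ for the Hodge star, so that $\alpha\wedge{*\beta}=g(\alpha,\beta)\,dA$. Integrals with no indicated domain are over $\T^2$.
\item Closedness of forms is meant in the sense of distributions. Two closed $L^2$ 1-forms satisfy
\begin{equation}\label{EStokes}
\int\alpha\wedge\beta=[\alpha]\wedge[\beta].
\end{equation}
\item $\langle\cdot,\cdot\rangle$ is the pairing between $H^1$ and $H_1$.
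\item $h(\tau)$ is the unique vector with $\|h(\tau)\|=\langle\gamma(\tau),h(\tau)\rangle=1$. Testing on $\gamma(\tau)$ and $\gamma'(\tau)$ gives
\begin{equation}\label{Eh}
\forall e\in H^1(\T^2,\R),\quad\langle e,h(\tau)\rangle=e\wedge\gamma'(\tau).
\end{equation}
\item $P$ is the period of $\gamma$, and $\cJ$ is the set of those $\tau$ for which $h(\tau)$ has irrational direction.
\end{itemize}
\end{notas}

For a Euclidean norm $N_0$, let $(e_1,e_2)$ be a positive orthonormal basis of the dual norm and let $\lambda=(e_1\wedge e_2)^{-1}$. The dual curve is $\gamma_0(\tau)=\cos(\lambda\tau)e_1+\sin(\lambda\tau)e_2$. Hence
\begin{equation}\label{Eellipse}
\kappa_0=\lambda^2,\qquad\gamma_0'(s)\wedge\gamma_0'(t)=\lambda\sin\lambda(t-s),\qquad\gamma_0(t)\wedge\gamma_0'(s)=\cos\lambda(t-s).
\end{equation}

\subsection{Contents of the sections}
\begin{itemize}
\item Section \ref{Spairs} gives the proof of Proposition \ref{Ppairs};
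\item Section \ref{Sexist} gives the proof of Proposition \ref{Pexist};
\item Theorems \ref{Tineq} and \ref{Tmain} and Corollaries \ref{Clength} and \ref{Chom} are deduced in Section \ref{Smain};
\item Section \ref{SKAM} treats KAM directions and does not depend on Section \ref{Sexist};
\item Section \ref{Sobstr} gives the proof of Corollary \ref{Cobstr};
\item Appendix \ref{App} states the classical results that we use.
\end{itemize}

\section{Proof of Proposition \ref{Ppairs}}\label{Spairs}

\subsection{The inequality}
Let $(\sigma_s,m_s)$ and $(\sigma_t,m_t)$ be the two pairs. We define the angle $\Delta$ almost everywhere by
$$\sigma_t=\cos\Delta\ \sigma_s+\sin\Delta\ {*\sigma_s}.$$
We apply \eqref{EStokes} to $\sigma_s\wedge m_s{*\sigma_s}$, to $\sigma_t\wedge m_s{*\sigma_s}$ and to $m_s{*\sigma_s}\wedge m_t{*\sigma_t}$. This gives
$$\int m_s\,dA=1,\qquad\int m_s\cos\Delta\,dA=\gamma(t)\wedge\gamma'(s),$$
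$$\int m_sm_t\sin\Delta\,dA=\gamma'(s)\wedge\gamma'(t).$$
In the same way $\int m_t\,dA=1$. We now use the Cauchy--Schwarz inequality twice, for the probability measure $m_s\,dA$, and H\"older's inequality once:
\begin{align}
\Big(\int m_sm_t\sin\Delta\,dA\Big)^2&\le\int m_s\sin^2\Delta\,dA\ \int m_sm_t^2\,dA,\label{E1}\\
\int m_s\sin^2\Delta\,dA&\le1-\Big(\int m_s\cos\Delta\,dA\Big)^2,\label{E2}\\
\int m_sm_t^2\,dA&\le\Big(\int m_s^3\,dA\Big)^{1/3}\Big(\int m_t^3\,dA\Big)^{2/3}.\label{E3}
\end{align}
Together they give the inequality of the proposition.

\subsection{The equality case}
Assume that the two sides are equal and non-zero. Then \eqref{E1}, \eqref{E2} and \eqref{E3} are equalities between positive numbers. Let $Z=\{m_s>0\}$. Up to null sets:
\begin{itemize}
\item by \eqref{E3}, $m_s$ and $m_t$ are proportional, hence equal since both have integral $1$;
\item by \eqref{E2}, $\cos\Delta$ is constant on $Z$;
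\item by \eqref{E1}, $\sin\Delta$ is a non-zero constant multiple of $m_t$ on $Z$.
\end{itemize}
So $\sin\Delta$ has constant sign and constant modulus on $Z$. Thus $\Delta$ is equal on $Z$ to a constant $\Delta_0$ with $\sin\Delta_0\ne0$, and $m_s=m_t$ is a positive constant multiple of the indicator function $1_Z$.

Let $\eta=1_Z\,\sigma_s$. By the definition of a calibrated pair, the two forms
$$1_Z\,{*\sigma_s}={*\eta}\qquad\text{and}\qquad1_Z\,{*\sigma_t}=\cos\Delta_0\ {*\eta}-\sin\Delta_0\ \eta$$
are closed. Hence $\eta$ is closed and coclosed, and it is smooth by elliptic regularity. The continuous function $|\eta|$ is almost everywhere equal to $1_Z$, and $Z$ has positive area. Therefore $|\eta|=1$ everywhere. So $(\eta,*\eta)$ is an orthonormal coframe made of closed forms, and $g$ is flat. \qed

\section{Proof of Proposition \ref{Pexist}}\label{Sexist}

We use the functions $S_\tau:\R^2\to\R$ and the $\tau$-rays of Appendix \ref{App}, with the normalization $S_\tau(0)=0$. The pair at $\tau$ will be $(dS_\tau,m)$, where $m\,{*dS_\tau}$ is a weak derivative of $dS_\tau$ with respect to $\tau$.

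If $\kappa(\tau)>0$, then $h$ is not constant on either side of $\tau$, so it takes the value $h(\tau)$ only once per period. Hence $\{\kappa>0\}\setminus\cJ$ is countable, and it is enough to deal with almost every $\tau\in\cJ$.

\subsection{Difference quotients at an irrational direction}

\begin{lemma}\label{Losc}
Let $\tau\in\cJ$ and $\varepsilon>0$. Every point of $\R^2$ has a neighbourhood on which the oscillation of $S_b-S_\tau$ is at most $\varepsilon|b-\tau|$, for all $b$ close enough to $\tau$.
\end{lemma}

\begin{proof}
The kernel of $\gamma'(\tau)$ is the irrational line $\R h(\tau)$. Continued fractions give a basis $(k_1,k_2)$ of $\Z^2$ such that $|\langle\gamma'(\tau),k_i\rangle|<\varepsilon/4$ and such that $h(\tau)$ lies in the open cone spanned by $k_1$ and $k_2$. Take $b\ne\tau$ close to $\tau$. Then $h(b)$ lies in the same cone, $h(b)\ne h(\tau)$, and
\begin{equation}\label{Ek}
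|\langle\gamma(b)-\gamma(\tau),k_i\rangle|\le\tfrac\varepsilon4|b-\tau|,\qquad i=1,2.
\end{equation}
Let $w=S_b-S_\tau$. Since $S_b$ and $S_\tau$ are 1-Lipschitz, $w$ is non-increasing along $\tau$-rays and non-decreasing along $b$-rays.

Choose shortest closed geodesics in the classes $k_1$ and $k_2$. Their lifts are minimizing lines. Distinct lifts of the same geodesic are disjoint, and lifts of different ones cross exactly once. So these lines cut the plane into compact quadrilaterals, with vertices of the form $o$, $o+k_1$, $o+k_1+k_2$, $o+k_2$.

We claim that $w$ is monotone along each line $L$ of this grid. The vectors $h(\tau)$ and $h(b)$ point to the same side of $L$. So the $\tau$-rays and the $b$-rays issued from $L$ enter the same component of $\R^2\setminus L$, and they never meet $L$ again. Orient $L$ so that, when we turn from its positive direction towards this side, we meet $h(\tau)$ before $h(b)$. Let $x$ come before $y$ on $L$. A $\tau$-ray from $x$ cuts the half-plane into two parts. A $b$-ray from $y$ starts in one part and, because of its asymptotic direction, ends in the other. So the two rays meet at a point $z$, and $w(y)\le w(z)\le w(x)$. This proves the claim.

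On the boundary of a quadrilateral $Q$, the extreme values of $w$ are therefore taken at vertices. From any $x\in Q$ we can follow a $\tau$-ray or a $b$-ray up to $\partial Q$, which gives $\min_{\partial Q}w\le w(x)\le\max_{\partial Q}w$. As $w(x+k)-w(x)=\langle\gamma(b)-\gamma(\tau),k\rangle$ for $k\in\Z^2$, we deduce from \eqref{Ek} that the oscillation of $w$ on $Q$ is at most $\frac\varepsilon2|b-\tau|$. The union of the quadrilaterals that contain a given point is the required neighbourhood.
\end{proof}

\begin{cor}\label{Ccont}
Let $\tau\in\cJ$ and $b_n\to\tau$ with $b_n\ne\tau$. A subsequence of $(S_{b_n}-S_\tau)/(b_n-\tau)$ converges locally uniformly to a continuous function $\varphi$ such that $\varphi-\gamma'(\tau)$ is periodic. In particular, $S_b\to S_\tau$ locally uniformly as $b\to\tau$.
\end{cor}

\begin{proof}
The linear parts of these quotients tend to $\gamma'(\tau)$. Their periodic parts vanish at $0$, and they form an equicontinuous sequence on $\T^2$ by Lemma \ref{Losc}. We conclude with the Arzel\`a--Ascoli theorem.
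\end{proof}

\subsection{Decomposition of the Liouville measure}
We fix a countable dense subset $D$ of $\cJ$, invariant by translation by $P$, and a point $\tau_0\in D$. From now on the parameters are taken in $[\tau_0,\tau_0+P]$.

\begin{notas}
\begin{itemize}
\item $Y_\tau\subset\T^2$ is the set where $S_\tau$ is not differentiable. The set $X=\T^2\setminus\bigcup_{b\in D}Y_b$ is Borel and has full area.
\item For $x\in X$, we parametrize the unit covectors $p$ at $x$ by their angle $\theta\in[0,2\pi)$ from $dS_{\tau_0}(x)$, so that $dp/d\theta={*p}$. The Liouville measure is $\cL=dA\,d\theta$.
\item $\theta_b(x)$ is the angle of $dS_b(x)$, with the convention $\theta_{\tau_0+P}=2\pi$. By Lemma \ref{Lorder}, $b\mapsto\theta_b(x)$ is strictly increasing on $D$.
\item The {\em label} of the covector $(x,\theta)$ is $\ft(x,\theta)=\inf\{b\in D;\ \theta_b(x)\ge\theta\}$. This is a Borel function.
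\end{itemize}
\end{notas}

\begin{lemma}\label{Lfibre}
Let $\tau\in\cJ\cap(\tau_0,\tau_0+P)$ and $x\in X\setminus Y_\tau$. Then $dS_b(x)\to dS_\tau(x)$ as $b\to\tau$ in $D$, and no unit covector at $x$ other than $dS_\tau(x)$ has label $\tau$.
\end{lemma}

\begin{proof}
The set $D$ accumulates at $\tau$ from both sides. So $\theta_b(x)$ has one-sided limits $\theta^-\le\theta^+$ at $\tau$, both in $(0,2\pi)$. A covector with label $\tau$ has its angle in $[\theta^-,\theta^+]$. By Corollary \ref{Ccont}, a limit of $b$-rays as $b\to\tau$ is a $\tau$-ray. There is only one $\tau$-ray from $x$, so $\theta^-$ and $\theta^+$ are both equal to the angle of $dS_\tau(x)$.
\end{proof}

Let $\tau<b$ be in $\cJ\cap(\tau_0,\tau_0+P)$. By the lemma, for almost every $x$ the covectors with label in $(\tau,b)$ form the arc from $dS_\tau(x)$ to $dS_b(x)$, up to its endpoints. The integral of $*p\,d\theta$ over this arc is $dS_b(x)-dS_\tau(x)$. Hence every continuous 1-form $\beta$ satisfies
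\begin{equation}\label{Earc}
\int_{\{\tau<\ft<b\}}g(\beta,p)\,d\cL=\int\beta\wedge(dS_b-dS_\tau).
\end{equation}

We disintegrate $\cL$ with respect to $\ft$. Let $\rho_\tau$ be the conditional measure at $\tau$, multiplied by the density at $\tau$ of the absolutely continuous part of $\ft_*\cL$. For Lebesgue almost every $\tau$, this is a finite measure concentrated on $\{\ft=\tau\}$. For every Borel function $F\ge0$ we have
\begin{equation}\label{Edom}
\int_{\tau_0}^{\tau_0+P}\rho_\tau(F)\,d\tau\le\cL(F).
\end{equation}
We apply Lebesgue's differentiation theorem to the measures $\ft_*(F\cL)$, for $F$ in a countable dense set of continuous functions that contains $1$. We get, for almost every $\tau$ and every continuous $F$,
\begin{equation}\label{Ediff}
\rho_\tau(F)=\lim_{\delta\to0^+}\frac1\delta\int_{\{\tau<\ft<\tau+\delta\}}F\,d\cL.
\end{equation}
Let $\cJ_1$ be a Borel subset of full measure in $\cJ\cap(\tau_0,\tau_0+P)$ on which $\rho_\tau$ is concentrated on $\{\ft=\tau\}$ and satisfies \eqref{Ediff}. For $\tau\in\cJ_1$ we set
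$$T_\tau(\beta)=\rho_\tau\big(g(\beta,p)\big).$$
This defines a vector valued measure on $\T^2$. We now show that the singularities of $S_\tau$ do not contribute to it.

\begin{lemma}\label{Lcurrent}
Let $\tau\in\cJ_1$. There are a continuous function $\varphi$, with $\varphi-\gamma'(\tau)$ periodic, and a finite positive measure $\mu_\tau$ on $X\setminus Y_\tau$ such that, for every smooth 1-form $\beta$,
$$T_\tau(\beta)=\int\beta\wedge d\varphi=\int g(\beta,dS_\tau)\,d\mu_\tau.$$
Moreover, the lift of $\mu_\tau$ to the graph of $dS_\tau$ is at most $\rho_\tau$.
\end{lemma}

\begin{proof}
We divide \eqref{Earc} by $b-\tau$ and let $b$ decrease to $\tau$ in $D$. By \eqref{Ediff} and Corollary \ref{Ccont}, we obtain the first equality in the sense of distributions. So $\varphi$ is continuous and locally of bounded variation. By Theorem \ref{TBV}, its derivative vanishes on the Borel subsets of $Y_\tau$, and so does $T_\tau$. Thus $T_\tau$ does not change if we restrict $\rho_\tau$ to the covectors based in $X\setminus Y_\tau$. By Lemma \ref{Lfibre}, this restriction is carried by the graph of $dS_\tau$. We take for $\mu_\tau$ its projection.
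\end{proof}

\subsection{Areas of convex hulls}
We write $\seg(z)=\frac12(z-\sin z)$ for the area between an arc of length $z\in[0,2\pi]$ of the unit circle and its chord.

\begin{lemma}\label{Lhull}
The convex hull of a closed subset of length $z$ of the unit circle has area at least $\seg(z)$.
\end{lemma}

\begin{proof}
If $u,v\ge0$ and $u+v\le2\pi$, then
$$\seg(u+v)-\seg(u)-\seg(v)=2\sin\tfrac u2\,\sin\tfrac v2\,\sin\tfrac{u+v}2\ge0.$$
Let $u_i$ be the lengths of the complementary arcs. The area of the hull is $\pi-\sum_i\seg(u_i)$, which is at least $\pi-\seg(2\pi-z)=\seg(z)$.
\end{proof}

For an open interval $I\subset(\tau_0,\tau_0+P)$ and $x\in X$, let $K_I(x)$ be the closure of $\{dS_b(x);\ b\in D\cap I\}$ in the unit circle at $x$. Let $z_I(x)$ be its length. The union $K_I$ of the sets $K_I(x)$ is Borel.

\begin{lemma}\label{Lz}
For every such interval $I$ and every continuous 1-form $\beta$,
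\begin{align}
\int\seg(z_I)\,dA&\le\area\big(\conv\gamma(I)\big),\label{Ez1}\\
\Big|\int_{I\cap\cJ_1}T_s(\beta)\,ds\Big|&\le\int|\beta|\,z_I\,dA.\label{Ez2}
\end{align}
\end{lemma}

\begin{proof}
Take $b_1<\dots<b_n$ in $D\cap I$ and set $b_{n+1}=b_1$. By \eqref{EStokes},
$$\int\frac12\sum_{i=1}^ndS_{b_i}\wedge dS_{b_{i+1}}=\frac12\sum_{i=1}^n\gamma(b_i)\wedge\gamma(b_{i+1}).$$
The right side is the area of a convex polygon with vertices on $\gamma(I)$. The covectors $dS_{b_i}(x)$ are in positive cyclic order, so the integrand is $dA$ times the area of their convex hull. We let $\{b_1,\dots,b_n\}$ increase to $D\cap I$. Monotone convergence gives
$$\int\area\big(\conv K_I(x)\big)\,dA\le\area\big(\conv\gamma(I)\big),$$
and \eqref{Ez1} follows from Lemma \ref{Lhull}.

Let $s\in I\cap\cJ_1$. By Lemma \ref{Lfibre}, we have $dS_s(x)\in K_I(x)$ for all $x\in X\setminus Y_s$. So Lemma \ref{Lcurrent} gives $|T_s(\beta)|\le\rho_s(|\beta|\,1_{K_I})$. We integrate in $s$ and use \eqref{Edom} to obtain \eqref{Ez2}.
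\end{proof}

\subsection{End of the proof}
Fix a countable set $\mathcal B$ of continuous 1-forms, dense for the uniform norm. Almost every $\tau\in\cJ_1$ has the following two properties:
\begin{itemize}
\item $\gamma'$ is differentiable at $\tau$;
\item $\tau$ is a Lebesgue point of $s\mapsto1_{\cJ_1}(s)T_s(\beta)$ for every $\beta\in\mathcal B$.
\end{itemize}
We fix such a $\tau$, and we write $I=(\tau,\tau+\delta)$ and $z_\delta=z_I$. As $\delta\to0$,
$$\area\big(\conv\gamma(I)\big)=\frac12\int_0^\delta\big(\gamma(\tau+u)-\gamma(\tau)\big)\wedge\gamma'(\tau+u)\,du=\frac{\kappa(\tau)}{12}\,\delta^3+o(\delta^3).$$
Let $f_\delta$ be equal to $z_\delta/\delta$ where $z_\delta\le\sqrt\delta$, and to $0$ elsewhere. The ratio $\seg(z)/z^3$ is bounded below on $(0,2\pi]$ by a positive constant, and it tends to $\frac1{12}$ at $0$. So \eqref{Ez1} gives
$$\limsup_{\delta\to0}\int f_\delta^3\,dA\le\kappa(\tau)\qquad\text{and}\qquad\int\Big|\frac{z_\delta}\delta-f_\delta\Big|\,dA\le\frac1{\delta^2}\int z_\delta^3\,dA=O(\delta).$$
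Along some sequence $\delta\to0$, the functions $f_\delta$ converge weakly in $L^3$ to a function $f\ge0$ with $\int f^3\,dA\le\kappa(\tau)$. We divide \eqref{Ez2} by $\delta$ and pass to the limit:
$$|T_\tau(\beta)|\le\int|\beta|\,f\,dA.$$
This holds for $\beta\in\mathcal B$, hence for every continuous $\beta$. By Lemma \ref{Lcurrent}, the total variation measure of $T_\tau$ is $\mu_\tau$. Therefore $\mu_\tau=m\,dA$ with $0\le m\le f$, and the same lemma now reads
$$d\varphi=m\,{*dS_\tau}.$$
So $m\,{*dS_\tau}$ is closed of class $\gamma'(\tau)$. Thus $(dS_\tau,m)$ is a calibrated pair at $\tau$, and its cubic mass is at most $\kappa(\tau)$. \qed

\section{Proofs of Theorems \ref{Tineq} and \ref{Tmain} and of Corollaries \ref{Clength} and \ref{Chom}}\label{Smain}

\subsection{Proof of Theorem \ref{Tineq}}
Let $\Sigma$ be the set of those $\tau$ with $\kappa(\tau)>0$ for which the conclusion of Proposition \ref{Pexist} holds. Inequality \eqref{Eineq} is Proposition \ref{Ppairs} with $K_s=\kappa(s)$ and $K_t=\kappa(t)$.

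As $\kappa(s)>0$, the only points of $\Gamma$ whose tangent is parallel to $\gamma'(s)$ are $\pm\gamma(s)$. So the left side of \eqref{Eineq} is non-zero when $\gamma(t)\ne\pm\gamma(s)$. The equality case then also follows from Proposition \ref{Ppairs}. \qed

\subsection{Proof of Theorem \ref{Tmain}}
We first turn the agreement of two norms into an agreement of the 2-jets of their dual curves.

\begin{lemma}\label{Ljets}
Let $N_0$ be a norm whose unit circle is smooth with positive curvature in an open cone $C$. Let $\gamma_0$ parametrize the dual arc, with $\gamma_0\wedge\gamma_0'=1$. Assume that $\|\cdot\|=N_0$ on a set of directions of $C$ of positive measure. Then there is a set $\Sigma_0\subset\Sigma$ of positive measure such that, for every $\tau\in\Sigma_0$, there is $\hat\tau$ with
$$\gamma(\tau)=\gamma_0(\hat\tau),\qquad\gamma'(\tau)=\gamma_0'(\hat\tau),\qquad\kappa(\tau)=\kappa_0(\hat\tau).$$
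\end{lemma}

\begin{proof}
From $\{h\in C;\ \|h\|=N_0(h)=1\}$ we remove the isolated points and the points with rational direction. These are countably many, so the remaining set $E$ has positive length. At each $h\in E$ both norms are differentiable, and their differentials agree. So $dN_0(h)$ belongs to both dual curves, and both have there the tangent line $\{e;\ \langle e,h\rangle=1\}$.

Since the curvature is positive, $dN_0(E)$ has positive length. Since $\gamma$ is Lipschitz, $E'=\gamma^{-1}(dN_0(E))$ has positive measure. Let $W$ be the smooth vector field along the dual arc of $N_0$ defined by $\gamma_0'=W(\gamma_0)$. The normalizations give $\gamma'=W(\gamma)$ on $E'$. At a non-isolated point of $E'$ where $\gamma'$ is differentiable, we can differentiate this relation along $E'$. We get $\gamma''=DW(\gamma)W(\gamma)$, which is the second derivative of $\gamma_0$ at the same point. So $\kappa=\kappa_0>0$ there. Almost every point of $E'$ is of this kind and belongs to $\Sigma$.
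\end{proof}

We apply the lemma to the stable norm $N_0$ of $g_0$, which is Euclidean. Choose $s,t\in\Sigma_0$ with $\gamma(t)\ne\pm\gamma(s)$. By \eqref{Eellipse}, both sides of \eqref{Eineq} are equal to $\lambda^2\sin^2\lambda(\hat t-\hat s)$. So $g$ is flat by Theorem \ref{Tineq}.

The stable norm of $g$ is then Euclidean. It agrees with $N_0$ in three pairwise non-parallel directions, so it is equal to $N_0$. Finally, a flat metric on $\T^2$ is isometric, by a diffeomorphism homotopic to the identity, to the constant metric given by its stable norm. \qed

\subsection{Proof of Corollary \ref{Clength}}
The set of directions in which the two stable norms agree is closed. Assume that it has measure zero. Then it can be covered by finitely many arcs of arbitrarily small total length. The integer points of the corresponding cones have arbitrarily small density. So $\{k;\ L_g(k)=L_{g_0}(k)\}$ has density zero, contrary to the hypothesis. Hence Theorem \ref{Tmain} applies. \qed

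\subsection{Proof of Corollary \ref{Chom}}
Let $g=2(E-V)|dx|^2$ be the Jacobi metric. Recall that $\overline H(c)=\inf_u\max_x\big(\frac12|c+du|^2+V\big)$ and that the dual stable norm of $c$ is $\inf_u\max_x|c+du|_g$. So $\{\overline H=E\}$ is the curve $\Gamma$ of $g$.

The curve $\Gamma$ and the ellipse are tangent at every non-isolated point of their intersection. Hence their support functions agree on a set of directions of positive measure. These support functions are the stable norm of $g$ and a Euclidean norm. By Theorem \ref{Tmain}, $g$ is flat. So $\log(E-V)$ is harmonic on $\T^2$, and $V$ is constant. \qed

\section{Proof of Theorem \ref{TKAM}}\label{SKAM}

\subsection{The calibrated pair of a KAM torus}
Let $\alpha$ be a continuous closed 1-form, and define $v_\alpha\in H_1(\T^2,\R)$ by $\langle e,v_\alpha\rangle=e\wedge[\alpha]$. For every $b$ we have $\langle\gamma(b),v_\alpha\rangle=\int dS_b\wedge\alpha\le\int|\alpha|\,dA$. Hence
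\begin{equation}\label{Emass}
\|v_\alpha\|\le\int|\alpha|\,dA.
\end{equation}

Consider a KAM torus, which is the graph of a form $\sigma$. An invariant surface in a regular energy level is Lagrangian, so $\sigma$ is closed. The invariant probability measure projects to $m\,dA$, where $m$ is continuous and positive. Its invariance means that $\alpha=m\,{*\sigma}$ is closed, and the rotation vector is $h=v_\alpha$.

We have $\|h\|\le1$ by \eqref{Emass}. Also $\langle[\sigma],h\rangle=1$, and $[\sigma]$ has dual norm at most $1$. So there is $\tau$ such that $[\sigma]=\gamma(\tau)$ and $h=h(\tau)$. By \eqref{Eh}, $[\alpha]=\gamma'(\tau)$. Thus $(\sigma,m)$ is a calibrated pair at $\tau$.

\begin{lemma}\label{LKAM}
Let $M=\int m^3\,dA$, and define $k$ by $\langle e,k\rangle=e\wedge\gamma(\tau)$. Then, as $\varepsilon\to0$,
$$\|h+\varepsilon k\|\le1+\frac{\varepsilon^2}{2M}+o(\varepsilon^2).$$
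\end{lemma}

\begin{proof}
Write $\sigma=dS$ and $m\,{*\sigma}=d\varphi$ on $\R^2$. The map $(S,\varphi)$ has positive Jacobian, and it intertwines the action of $\Z^2$ with that of a lattice $\Lambda$. It induces a covering $\T^2\to\R^2/\Lambda$ that is bijective on fundamental groups, hence a $C^1$ diffeomorphism. In these coordinates:
\begin{itemize}
\item $\mu=m\,dA=dS\wedge d\varphi$ is the Haar probability measure;
\item $dS$ and $d\varphi$ are orthogonal, with norms $1$ and $m$;
\item $\partial_S$ generates an irrational linear flow.
\end{itemize}
Let $u$ be a trigonometric polynomial on $\R^2/\Lambda$. We apply \eqref{Emass} to the form $d\varphi+\varepsilon\,d(S+u)$:
\begin{align*}
\|h+\varepsilon k\|&\le\int\sqrt{(1+\varepsilon\,\partial_\varphi u)^2+\varepsilon^2m^{-2}(1+\partial_Su)^2}\ d\mu\\
&=1+\frac{\varepsilon^2}2\int m^{-2}(1+\partial_Su)^2\,d\mu+O(\varepsilon^3).
\end{align*}
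By irrationality, every trigonometric polynomial with zero mean is of the form $\partial_Su$. So $1+\partial_Su$ can be taken uniformly close to $m^2/M$, whose $\mu$-mean is $1$. The last integral is then as close as we want to $M^{-2}\int m^2\,d\mu=1/M$.
\end{proof}

\subsection{End of the proof}
Assume that the stable norm has second order contact at $h$ with a Euclidean norm $N_0$. We use the notations of \eqref{Eellipse}. First order contact gives $\hat\tau$ such that $\gamma(\tau)=\gamma_0(\hat\tau)$ and $\gamma'(\tau)=\gamma_0'(\hat\tau)$.

The covectors $\gamma_0'(\hat\tau)$ and $\gamma_0(\hat\tau)$ are orthogonal, with norms $\lambda$ and $1$. Their images under the identification given by $\wedge$ are $h$ and $k$, and this identification is a similarity. So $h$ and $k$ are $N_0$-orthogonal, with norms $1$ and $1/\lambda$. Hence
$$\|h+\varepsilon k\|=N_0(h+\varepsilon k)+o(\varepsilon^2)=1+\frac{\varepsilon^2}{2\lambda^2}+o(\varepsilon^2).$$
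Lemma \ref{LKAM} gives $M\le\lambda^2$.

This applies to both KAM directions. We use Proposition \ref{Ppairs} with $K_s=K_t=\lambda^2$. By \eqref{Eellipse}, both sides are equal to $\lambda^2\sin^2\lambda(\hat t-\hat s)$. This is non-zero because the two directions are not parallel. So $g$ is flat. \qed

\section{Some forbidden arcs}\label{Sobstr}

\subsection{Proof of the first part of Corollary \ref{Cobstr}}
Assume that a stable norm agrees with $N_0$ on a set of directions of $C$ of positive measure. We take a non-isolated point of the set $\Sigma_0$ of Lemma \ref{Ljets}, and we shift the parameter of $\gamma_0$ so that this point corresponds to $0$. Let $y(t)=\gamma_0(t)\wedge\gamma_0'(0)$. By Theorem \ref{Tineq}, there is a sequence of non-zero $t\to0$ along which
\begin{equation}\label{Ey}
y'(t)^2\le\big(1-y(t)^2\big)\,\kappa_0(0)^{1/3}\kappa_0(t)^{2/3}.
\end{equation}
We have $y''=-\kappa_0y$, $y(0)=1$ and $y'(0)=0$. Write
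$$\kappa_0(t)=K\big(1+at+\tfrac b2t^2+O(t^3)\big).$$
Then
\begin{align*}
-y'(t)&=Kt\Big(1+\frac a2t+\frac{b-K}6t^2+O(t^3)\Big),\\
1-y(t)^2&=Kt^2\Big(1+\frac a3t+\frac{b-4K}{12}t^2+O(t^3)\Big).
\end{align*}
We divide \eqref{Ey} by $K^2t^2$ and take logarithms. The two sides become
$$at+\Big(\frac{b-K}3-\frac{a^2}4\Big)t^2+O(t^3)\qquad\text{and}\qquad at+\Big(\frac{5b-4K}{12}-\frac{7a^2}{18}\Big)t^2+O(t^3).$$
Hence $\frac b{12}-\frac{5a^2}{36}\ge0$, that is $b\ge\frac53a^2$. But
$$\big(\kappa_0^{-2/3}\big)''(0)=-\tfrac23K^{-2/3}\big(b-\tfrac53a^2\big),$$
and this was assumed to be positive. This is a contradiction. \qed

\subsection{The $\ell^q$ norms}
Let $1<q<2$, and let $r>2$ be the conjugate exponent. The four open quadrants are alike, so we work in the first one. The dual arc is $\gamma_0=(u,v)$ with $u^r+v^r=1$ and $\gamma_0'=(-v^{r-1},u^{r-1})$. We find
$$\kappa_0=(r-1)(uv)^{r-2},\qquad(uv)'=u^r-v^r,\qquad(uv)''=-2r(uv)^{r-1}<0.$$
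So $\kappa_0^{-2/3}$ is a positive multiple of a negative power of $uv$, and $uv$ is positive with negative second derivative. Hence $(\kappa_0^{-2/3})''>0$, and the first part applies. \qed

\appendix

\section{Minimizing geodesics on the 2-torus}\label{App}

We collect here the results quoted in the proofs. A geodesic of $(\R^2,g)$ is {\em minimizing} if it realizes the distance $d$ between any two of its points.

\begin{theorem}[\cite{Hed,Ban1}]
The difference $d(x,y)-\|y-x\|$ is bounded, and $L_g(k)=\|k\|$ for all $k\in\Z^2$. The lifts of a shortest closed geodesic in a non-zero class are minimizing.
\end{theorem}

\begin{theorem}[\cite{Mather,Ban2}]
The unit ball of the stable norm is strictly convex, and the stable norm is differentiable at every vector with irrational direction.
\end{theorem}

It follows that $\Gamma$ is $C^1$, and that $h(\tau)$ turns continuously and monotonically, once per period. It takes each irrational direction only once per period. In particular $\cJ$ accumulates at each of its points from both sides.

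The next statement is the weak KAM theorem for the geodesic flow.

\begin{theorem}[\cite{Fathi}; see also \cite{Ban2,CS}]
For every $\tau$ there is a function $S_\tau:\R^2\to\R$ such that
\begin{itemize}
\item $S_\tau-\gamma(\tau)$ is $\Z^2$-periodic, where $\gamma(\tau)$ is seen as a linear function;
\item $S_\tau$ is 1-Lipschitz for $d$ and locally semiconvex;
\item every $x\in\R^2$ is the origin of a unit speed curve $r:[0,\infty)\to\R^2$ with $S_\tau(r(t))=S_\tau(x)+t$ for all $t\ge0$.
\end{itemize}
\end{theorem}

We call such a curve a {\em $\tau$-ray}. It is a minimizing geodesic. If $S_\tau$ is differentiable at $x$, then $|dS_\tau(x)|=1$ and there is only one $\tau$-ray from $x$, whose initial covector is $dS_\tau(x)$.

A minimizing curve has no corner. Hence two distinct minimizing rays with the same origin never meet again, and two distinct minimizing lines meet at most once. Likewise, a minimizing ray issued from a minimizing line either lies in this line or never meets it again.

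\begin{lemma}\label{Lorder}
Every $\tau$-ray satisfies $r(t)/t\to h(\tau)$ as $t\to\infty$. Let $a<b<c<a+P$ be in $\cJ$, and assume that $S_a$, $S_b$ and $S_c$ are differentiable at $x$. Then $dS_a(x)$, $dS_b(x)$, $dS_c(x)$ are distinct and in positive cyclic order.
\end{lemma}

\begin{proof}
Any limit point $v$ of $r(t)/t$ satisfies $\|v\|=\langle\gamma(\tau),v\rangle=1$, so it is $h(\tau)$. The three rays from $x$ have distinct asymptotic directions, so they meet only at $x$. Hence their initial vectors are in the same cyclic order as $h(a)$, $h(b)$, $h(c)$.
\end{proof}

Finally, we need two facts from geometric measure theory.

\begin{theorem}\label{TBV}
\leavevmode
\begin{itemize}
\item The set where a locally semiconvex function on $\R^2$ is not differentiable is countably 1-rectifiable {\rm\cite[Section 4.1]{CS}}.
\item The distributional derivative of a continuous function of locally bounded variation on $\R^2$ vanishes on every Borel set that is $\sigma$-finite for the 1-dimensional Hausdorff measure {\rm\cite[Proposition 3.92]{AFP}}.
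\end{itemize}
\end{theorem}

\end{document}
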